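\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\VV}{\mathbb V}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dirr}{\delta_{\mathrm{irr}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Virasoro sewing and semiample divisors]
{Virasoro sewing and semiample divisors on moduli spaces of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Introduction}
In \cite{GKM}, A. Gibney, S. Keel and I. Morrison reduced the study of
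nef divisors on the moduli space $\Mb_g$ of stable curves to genus
zero. They showed that
\begin{equation} \label{D}
D = a\la - \beta\dirr - \sum_{i=1}^{[g/2]} b_i\delta_i
\end{equation}
is nef if and only if its coefficients satisfy a list of linear
inequalities and its pull-back $E$ to $\Mb_{0,g}$, by the map attaching
$g$ fixed elliptic tails, is nef. They also asked for all the
contractions of $\Mb_g$, that is, for the nef divisors which are
semiample.

In positive characteristic, a theorem of Keel (\cite{Ke}) reduces this
question to the boundary. Over $\CC$ that theorem fails, and
$\Mb_{g,1}$ carries a nef divisor which is not semiample as soon as
$g\geq 3$ (\cite{Ke}; see \cite{Ch} for further examples). For $\Mb_g$
over $\CC$, the question had to our knowledge been settled only for
$g=2$ (see \cite{Ha}) and, by W. Rulla, for $g=3$ (\cite{Ru}). In higher
genus, particular divisors were known to be semiample. Among them are
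$\la$, the divisor $10\la-\delta-\delta_1$ of B. Hassett and D. Hyeon
(\cite{HH}; $\delta$ is the total boundary), and $12\la-\dirr$ for
$g\leq 11$, which comes from the perfect cone compactification of
$\mathcal A_g$ (\cite{SB,AB}).

In this paper, we prove that over $\CC$, {\em every nef divisor on
$\Mb_4$, $\Mb_5$ and $\Mb_6$ is semiample} (Thm.\ \ref{low}). We deduce
this from a result valid in all genera (Thm.\ \ref{main}): if $D$ is
nef and
\begin{equation} \label{strict}
b_i+b_j>b_{i+j} \quad \text{whenever } i+j<g,\ b_i\neq 0,\ b_j\neq 0
\end{equation}
(where $b_{g-i}=b_i$), then $D$ is semiample if and only if $E$ is. By
the genus zero results of H.-B. Moon and D. Swinarski (\cite{MS}), all
such $D$ are therefore semiample when $g\leq 19$.

Condition (\ref{strict}) allows some of the $b_i$ to vanish, and this
case is our main concern. The divisor $D$ then has degree zero on the
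curves obtained by moving a node along a fixed component, of any genus.
Keel's counterexample comes from curves of this kind. We obtain for
instance (Cor.\ \ref{families}) that for every $g\geq 3$,
\begin{equation} \label{Dgd}
12\la-\dirr \quad\text{and}\quad
D_{g,d}=10\la-\dirr-2\sum_{d\nmid i}\delta_i \qquad (d\mid g,\ d\geq 2)
\end{equation}
are semiample. The morphism defined by $D_{4,2}$ contracts the divisor
$\Delta_2$ of $\Mb_4$ to a point.

The difficulty in characteristic zero is to extend sections from the
boundary to its infinitesimal neighborhoods. We do this using
correlation functions. A section $F$ of $\la^{c/2}$ may be viewed as the
partition function of a conformal block for the Virasoro algebra with
central charge $c$. Given two such sections $F$ and $F'$, in genera $i$
and $g-i$, the series
$$
F*F' = F\otimes F' + \frac{2t^2}{c}\,L_{-2}F\otimes L_{-2}F'
+\frac{t^3}{2c}\,L_{-3}F\otimes L_{-3}F'+\cdots
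$$
in the smoothing parameter $t$ defines a section on the formal
neighborhood of $\Delta_i$ (sect.\ \ref{corr}). We use these products to
reduce the problem to divisors with nonzero $b_i$ (sect.\ \ref{zero}).
These are treated in sect.\ \ref{nonzero}, where Verma modules take the
place of the vacuum module.

The tools from conformal field theory are classical. The Virasoro action
on moduli spaces is that of \cite{Ko,BS,ADKP}, the sewing formulas are
those of \cite{BPZ,TUY}, and the identification of conformal blocks with
sections over moduli space goes back to \cite{FS}. Sewing was recently
used in \cite{CC} to study the Teichm\"uller modular forms attached to
vertex algebras. The reduction of semiampleness to a thickening of the
exceptional locus follows \cite{Ke,Bi}.

We have not been able to remove condition (\ref{strict}) for $g\geq 7$;
see Rem.\ \ref{left}.

\section{Divisors on $\Mb_g$} \label{divisors}

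We work over $\CC$, on the moduli stacks, and divisor classes have
rational coefficients. A divisor is semiample if some positive multiple
of it is base point free. We write $m\gg0$ for ``$m$ large and divisible
enough''.

Let $g\geq3$ and let $D$ be given by (\ref{D}). Set $b_{g-i}=b_i$ and
$b_0=b_g=0$. Consider the inequalities, with positive indices,
\begin{gather}
a-12\beta+b_1\geq0,\qquad 2\beta\geq b_i\geq0, \label{F1}\\
b_i+b_j\geq b_{i+j} \qquad (i+j<g), \label{F2}\\
b_i+b_j+b_k+b_l\geq b_{i+j}+b_{i+k}+b_{i+l}\qquad(i+j+k+l=g). \label{F3}
\end{gather}
The pull-back of $D$ to $\Mb_{0,g}$ is
$$
E=b_1\sum_{j=1}^g\psi_j-\sum_T b_{|T|}\delta_T,
$$
where $\delta_T=\delta_{T^c}$ runs over the boundary divisors. The
exceptional locus of a nef divisor is the union of the subvarieties of
positive dimension on which it is not big. We will use the following
results.

(A) $D$ is nef if and only if (\ref{F1}), (\ref{F2}), (\ref{F3}) hold and
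$E$ is nef (\cite{GKM}, Thms.\ 0.3 and 2.1). The nefness of $E$ implies
(\ref{F3}).

(B) For $h\geq2$, a nonzero nef divisor on $\Mb_{h,n}$ is either pulled
back by a map forgetting a point, or is big with exceptional locus in
the boundary (\cite{GKM}, Thm.\ 0.9).

(C) The exceptional locus of a nef divisor $L$ on a projective variety
is its augmented base locus $\mathbf B_+(L)$ (\cite{Bi}).

(D) For $g\leq19$, every $S_g$-invariant nef divisor on $\Mb_{0,g}$ is
semiample (\cite{MS}, Thm.\ 4.1).

\begin{lemma} \label{period}
Assume that $D$ is nef, and let $d$ be the least positive integer with
$b_d=0$. Then $d$ divides $g$, $b_i$ depends only on $\pm i$ modulo $d$,
and $b_i=0$ if and only if $d$ divides $i$.
\end{lemma}

{\em Proof.} By (\ref{F1}) and (\ref{F2}), $i\mapsto b_i$ is an even,
nonnegative and subadditive function on $\ZZ/g\ZZ$. Its zeroes therefore
form a subgroup, and it is constant on the cosets. \hfill\qed\medskip

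\begin{lemma} \label{ext}
Let $X$ be a product of stacks $\Mb_{h,n}$, $L$ a nef divisor, $B$ an
effective Cartier divisor and $G$ a line bundle on $X$. Assume either
that

a) $\mathbf B_+(L)$ is contained in $B$, or that

b) $G=\cO_X$ and $L-\eps B$ is semiample for all small $\eps>0$.

\noindent
Then for any $N$ there is $N'\geq N$ such that for $m\gg0$, each section
of $G(mL)$ over $N'B$ agrees over $NB$ with a global section. Moreover,
$mL-NB$ has no base point outside $B$ for $m\gg0$.
\end{lemma}

{\em Proof.} This is a consequence of Fujita's vanishing theorem; the
details are in sect.\ \ref{app:ext}. \hfill\qed

\section{Correlation functions and sewing} \label{corr}

\subsection{Action of the Virasoro algebra} \label{action}

Let $\cX_{h,n}$ be the stack of stable $n$-pointed curves of genus $h$
with a formal coordinate at each marked point. Regluing the formal disc
at the $i$th point defines vector fields $\theta_p^{(i)}$, $p\in\ZZ$, on
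$\cX_{h,n}$. We normalize $\theta_p$ so that it changes the Laurent
expansion $f(z)$ of a function by $z^{p+1}f'(z)$. Regluing does not
affect the neighborhoods of the nodes, so these vector fields are
tangent to each branch of the boundary.

To lift this action to powers of $\la$, we use the following model (see
\cite{TUY,Fa,DGT1}). Let $H$ be the basic module over the affine algebra
of type $E_8$. Its Sugawara operators $L^H_p$ have central charge $8$.
The coinvariants of $H^{\otimes n}$ form a line bundle $\VV$ on
$\Mb_{h,n}$, of class $4\la$. Insertion of the vacuum vector identifies
$\VV$ with its pull-backs by the forgetful maps, and this defines $\VV$
on $\Mb_h$. The operators
$$
L_p^{(i)}=\theta_p^{(i)}+(L_p^H)^{(i)}
$$
act on the local sections of $\VV$ over $\cX_{h,n}$.

By the Leibniz rule, we get for each integer $w>0$ an action of $n$
commuting Virasoro algebras on the sections of $\VV^w$, with central
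charge $c=8w$. It has the following properties.

1) It does not decrease the order of vanishing along any branch of the
boundary.

2) The sections of $\VV^w\otimes\bigotimes_i\psi_i^{N_i}$ on $\Mb_{h,n}$
are the sections $s$ of $\VV^w$ on $\cX_{h,n}$ such that
$L_0^{(i)}s=N_is$ and $L_p^{(i)}s=0$ for $p>0$.

3) Over smooth curves, pull-back by the map forgetting the $i$th point
commutes with the $L_p^{(j)}$, $j\neq i$, and its image is annihilated by
the $L_p^{(i)}$, $p\geq-1$.

If $D$ is given by (\ref{D}) with $a>0$ and $m\gg0$, we set $w=ma/4$. We
identify $\cO(mD)$ with the sheaf of sections of $\VV^w$ which vanish to
order $m\beta$ along $\dirr$ and $mb_i$ along $\delta_i$. The
{\em coefficient} of a node is $\beta$ if the node is nonseparating, and
$b_i$ if it cuts off a curve of genus $i$.

\subsection{Expansions along a stratum}

Let $\Gamma$ be a stable graph of genus $g$, and let $\Mb_\Gamma$ and
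$\cX_\Gamma$ be the products of the $\Mb_{h_v,n_v}$ and of the
$\cX_{h_v,n_v}$ over its vertices. The gluing map $\Mb_\Gamma\to\Mb_g$ is
unramified, so $\Mb_\Gamma$ has a formal neighborhood
$\widehat\cM_\Gamma$. Its conormal bundle is
$\bigoplus_e\psi'_e\otimes\psi''_e$, where $e$ runs over the edges and the
primes refer to the two halves of $e$.

The equations $z'_ez''_e=t_e$ define the plumbing map
$$
\cX_\Gamma\times\operatorname{Spf}\CC[[(t_e)]]\to\widehat\cM_\Gamma .
$$
The branch of the boundary attached to $e$ pulls back to $t_e=0$. The
other branches pull back to the boundary branches of $\cX_\Gamma$.

Let $M$ be a graded Virasoro module with a nondegenerate symmetric form,
for which $L_p$ is adjoint to $L_{-p}$. Set
$$
\gamma_M(t)=\sum_u t^{|u|}\,u\otimes u^*,
$$
where $(u)$ and $(u^*)$ are dual homogeneous bases and $|u|$ is the
eigenvalue of $L_0$. Then $s=\gamma_M(t)$ satisfies
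\begin{equation} \label{glue}
L'_0s=L''_0s=t\pa_ts,\qquad L'_ps=t^pL''_{-p}s,\qquad
L''_ps=t^pL'_{-p}s\quad(p>0).
\end{equation}

The sewing theorem (\cite{TUY}; \cite{DGT2}, Thm.\ 8.5.1) states that
$v\mapsto v\otimes\bigotimes_e\gamma_H(t_e)$ identifies the pull-back of
$\VV$ by the plumbing map with $(\boxtimes_v\VV)[[(t_e)]]$; here $v$ is
inserted at auxiliary marked points. A section of $\VV^w$ on
$\widehat\cM_\Gamma$ has therefore an {\em expansion} $\sum_N t^Ns_N$,
where $N=(N_e)$ and the $s_N$ are sections over $\cX_\Gamma$.

The same construction applies to graphs with legs. It is clear from the
formula that expansion commutes with the Virasoro operators at the legs
and with forgetting legs, and that it can be performed one edge at a
time.

\begin{prop} \label{expansion}
Expansion is a bijection from the local sections of $\VV^w$ on
$\widehat\cM_\Gamma$ to the series which satisfy (\ref{glue}) at each
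edge.
\end{prop}

{\em Proof.} For $p\geq0$, $z'^p(z'\pa_{z'}-z''\pa_{z''})$ is a
$t$-linear derivation of the ring $\CC[[z',z'',t]]/(z'z''-t)$. Its
restrictions to the two punctured discs are $z'^{p+1}\pa_{z'}$ and
$-t^pz''^{1-p}\pa_{z''}$. Hence $\theta'_p-t^p\theta''_{-p}$ does not
change the plumbed curve, and neither does
$\theta''_p-t^p\theta'_{-p}$. The same holds for $\theta'_0-t\pa_t$,
which rescales $z'$ and $t$ by the same factor. Expansions of functions
therefore satisfy (\ref{glue}). Since $\gamma_H(t)$ satisfies
(\ref{glue}), so do the expansions of sections of $\VV$, and of $\VV^w$.

Conversely, let $s$ satisfy (\ref{glue}) and let $t^Ns_N$ be a term of
lowest total degree in $s$. At both halves of $e$, $s_N$ has weight
$N_e$ and is annihilated by the $L_p$, $p>0$. By property 2), it is a
section of $\VV^w\otimes\bigotimes_e(\psi'_e\otimes\psi''_e)^{N_e}$ on
$\Mb_\Gamma$. These sheaves are the graded pieces of $\VV^w$ on
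$\widehat\cM_\Gamma$. Thus expansion is bijective on the associated
graded sheaves, and the result follows by completeness.
\hfill\qed\medskip

\subsection{Sewing through the vacuum module}

Let $V$ be the vacuum module of central charge $c=8w$, generated by a
vector annihilated by the $L_p$, $p\geq-1$. As $c>1$, $V$ is
irreducible, and so are the Verma modules $M(c,N)$ with $N>0$ (see
\cite{KR,GK}). Their Shapovalov forms are therefore nondegenerate.

Set $\Mb_1=\Mb_{1,1}$, and let $F$ be a section of $\VV^w$ on $\Mb_h$,
$h\geq1$. By property 3), the pull-back of $F$ to $\cX_{h,n}$ is a vacuum
vector at each point. (For $h=1$, $F$ is a modular form, and its
pull-back does not depend on the point chosen as the origin.) It
therefore defines a morphism of modules
$$
u_1\otimes\cdots\otimes u_n\mapsto F(u_1,\ldots,u_n)
$$
from $V^{\otimes n}$ to the sections of $\VV^w$ over $\cX_{h,n}$. These
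are the correlation functions of $F$.

For sections $F$ and $F'$ of $\VV^w$ on $\Mb_h$ and $\Mb_{h'}$, set
\begin{equation} \label{star}
F*F'=\sum_u t^{|u|}\,F(u)\otimes F'(u^*).
\end{equation}
This is the image of $\gamma_V(t)$. By Prop.\ \ref{expansion}, it is a
section of $\VV^w$ on the formal neighborhood of
$\Mb_{h,1}\times\Mb_{h',1}$ in $\Mb_{h+h'}$. It is symmetric in $F$ and
$F'$, and its leading term is $F\otimes F'$.

\subsection{Sewing through Verma modules}

Let $Y_N\subset\widehat\cM_\Gamma$ be defined by the $N$th power of the
ideal of $\Mb_\Gamma$. For a multi-index $\nu\geq0$, set
$G_\nu=\bigotimes_e(\psi'_e\otimes\psi''_e)^{\nu_e}$. Fix a set of
vertices of $\Gamma$, and let $B$ be the divisor of $\widehat\cM_\Gamma$
where one of the corresponding components has a node.

\begin{prop} \label{split}
Assume that $a$, $\beta$ and $b_1,\ldots,b_{g-1}$ are positive. For
$m\gg0$, there is an isomorphism of sheaves of vector spaces
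$$
\bigoplus_{|\nu|<N}G_\nu(mD)\to\cO_{Y_N}(mD)
$$
on $\Mb_\Gamma$, which is the identity on the graded pieces. For each
$n$, it identifies the sections vanishing on $nB$ on the two sides.
\end{prop}

{\em Proof.} Let $c_e$ be the coefficient of the node $e$. A local
section $s$ of $G_\nu(mD)$ is a highest weight vector of weight
$N_e=mc_e+\nu_e>0$ at both halves of $e$. It defines a morphism from
$\bigotimes_eM(c,N_e)^{\otimes2}$ to the sections over $\cX_\Gamma$. Let
$\tilde s$ be the image of $\bigotimes_e\gamma_{M(c,N_e)}(t_e)$.

By Prop.\ \ref{expansion}, $\tilde s$ is a section of $\VV^w$ on
$\widehat\cM_\Gamma$, with leading term $s$. It is divisible by
$\prod_et_e^{N_e}$, and by property 1) it vanishes along the other
boundary branches at least as much as $s$ does. So $s\mapsto\tilde s$
defines the required map, for $mD$ and for each $mD-nB$. It is
bijective in each case, because it is so on the graded pieces.
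\hfill\qed

\section{Divisors with vanishing coefficients} \label{zero}

In this section, $D$ is a nef divisor with $\beta>0$, and the integer
$d$ of Lemma \ref{period} is less than $g$. For $h=d,2d,\ldots,g$, define
on $\Mb_h$
$$
D_h=a\la-\beta\dirr-\sum_{i=1}^{[h/2]}b_i\delta_i,\qquad
Z_h=\sum_{0<i\leq h/2,\ d\mid i}\delta_i .
$$
Then $Z_h$ is a normal crossing divisor and $Z_d=0$. If $d$ divides $i$,
Lemma \ref{period} shows that the restriction of $\cO(mD_h)$ to
$\Mb_{i,1}\times\Mb_{h-i,1}$ is the pull-back of
$\cO(mD_i)\boxtimes\cO(mD_{h-i})$. By property 1), if $F$ and $F'$ are
sections of $mD_i$ and $mD_{h-i}$, then $F*F'$ is a formal section of
$mD_h$.

\subsection{Construction of sections}

\begin{prop} \label{reduce}
Assume that $D_h-\eps Z_h$ is semiample for $h=d,2d,\ldots,g$ and all
small $\eps>0$. Then $D$ is semiample.
\end{prop}

{\em Proof.} Fix $x$ in $\Mb_g$. Define finite sets
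$\Sigma_h\subset\Mb_h$ by decreasing induction: $\Sigma_g=\{x\}$, and
whenever a curve of $\Sigma_h$ has a node separating it in genera $i$
and $h-i$, with $d\mid i$, we put the images of its two halves in
$\Sigma_i$ and $\Sigma_{h-i}$.

Choose integers $N_h$ and $N'_h$, also by decreasing induction. Set
$N_g=1$, let $N'_h$ be attached to $N_h$ by Lemma \ref{ext}, b) for
$(D_h,Z_h)$, and take $N_{h'}\geq N'_h$ for all $h'<h$. Now fix $m\gg0$.
We will construct, by increasing induction on $h$, sections $F_h$ of
$mD_h$ which vanish at no point of $\Sigma_h$ and satisfy
\begin{equation} \label{pure}
F_h\equiv F_i*F_{h-i}\mod t^{N_h}\qquad(0<i<h,\ d\mid i).
\end{equation}
For $h=g$, this proves the Proposition.

Assume that the $F_{h'}$, $h'<h$, are constructed, and set $N=N'_h$. Let
us show that the $F_i*F_{h-i}$ glue to a section of $mD_h$ over $NZ_h$.
Locally $Z_h$ is given by $t_1\cdots t_r=0$, and we have one section
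modulo each $t_j^N$. These glue if they agree pairwise modulo
$(t_j^N,t_k^N)$. The quotient by this ideal has no embedded components,
so it suffices to compare them over curves with exactly two nodes.

Such a curve is a chain of three smooth curves, whose genera
$h_1,h_2,h_3$ are positive multiples of $d$. Let $t$ and $t'$ be the
parameters of the two nodes. The section attached to the first node is
$$
\sum_ut^{|u|}F_{h_1}(u)\otimes F_{h_2+h_3}(u^*).
$$
By (\ref{pure}), the expansion of $F_{h_2+h_3}$ at the second node is
$F_{h_2}*F_{h_3}$ modulo $t'^N$. Expansion commutes with adding a point on
the middle component and with the Virasoro operators at that point.
Modulo $t'^N$, our section is therefore equal to
$$
\sum_{u,v}t^{|u|}t'^{|v|}\,
F_{h_1}(u)\otimes F_{h_2}(u^*,v)\otimes F_{h_3}(v^*).
$$
In the same way, the section attached to the second node is equal to
this series modulo $t^N$. So the sections glue.

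Lemma \ref{ext} now gives a global section $F_h$ satisfying
(\ref{pure}). Its value at a point of $\Sigma_h\cap Z_h$ is that of some
$F_i\otimes F_{h-i}$, which is nonzero. As $mD_h-N_hZ_h$ has no base
point outside $Z_h$, we may add a general section of it to make $F_h$
nonzero at the other points of $\Sigma_h$. \hfill\qed\medskip

\subsection{The divisors $D_h-\eps Z_h$}

\begin{lemma} \label{ineq}
Assume (\ref{strict}). For $h\geq3$ and small $\eps>0$, the divisor
$D_h-\eps Z_h$ satisfies (\ref{F1}), (\ref{F3}) and (\ref{strict}) in
genus $h$, and all its coefficients are positive.
\end{lemma}

{\em Proof.} By Lemma \ref{period}, $D_h$ satisfies these inequalities
(add $g-h$ to $l$ in (\ref{F3})). We are replacing the zero coefficients
by $\eps$. This clearly preserves (\ref{F1}). If $d$ divides $j$, the
two sides of (\ref{F2}) now differ by $\eps$. If $d$ divides neither $i$
nor $j$, (\ref{F2}) was already strict.

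Consider (\ref{F3}). If $d$ divides one of $i,j,k,l$, its two sides now
differ by $\eps$. If $d$ divides none of them and none of their pairwise
sums, it is unchanged. In the remaining case, we may assume that $d$
divides $i+j$. Then $b_j=b_i$, and for $\eps=0$ the difference of the two
sides is $(b_i+b_k-b_{i+k})+(b_i+b_l-b_{i+l})>0$. \hfill\qed\medskip

\subsection{Restriction to genus zero} \label{genus0}

Let $X$ be a finite set. A section of $\bigotimes_{i\in X}\psi_i^\mu$ on
$\cM_{0,X}$ is a $PGL_2$-invariant form $s=s(x)\prod_i(dx_i)^\mu$. For
$T\subset X$, let $\ord_Ts$ be its order at $\tau=0$ after the
substitution $x_i=x_0+\tau y_i$, $dx_i=\tau\,dy_i$ for $i\in T$. It is $0$
if $T$ or $T^c$ is empty, $\mu$ if $T$ or $T^c$ is a point, and the order
of $s$ along $\delta_T$ otherwise. These definitions also make sense for
$|X|=2$, with $s=(dx_1dx_2/(x_1-x_2)^2)^\mu$.

If $X$ is the disjoint union of sets $X_j$ carrying forms $s_j$, then
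$$
\ord_T\prod_js_j=\sum_j\ord_{T\cap X_j}s_j .
$$
We say that $T$ {\em splits} $X_j$ if both $T$ and $T^c$ meet $X_j$.

Given a cyclic order on $X$, with successor map $i\mapsto i^+$, set
$$
\omega_X=\prod_{i\in X}\frac{dx_i}{x_i-x_{i^+}} .
$$
For $T\neq\emptyset,X$, $\ord_T\omega_X$ is the number of maximal arcs
contained in $T$. (Cyclic orders are used in a similar way in
\cite{Fe}.)

Suppose that $d\geq2$ divides $|X|$, and let $x$ be a point of
$\Mb_{0,X}$. We identify the edges of its dual tree with subsets $T$ of
$X$. Cut the tree along the edges with $d\mid|T|$, and let
$X_1,\ldots,X_q$ be the nonempty sets of marked points on the pieces. We
call this the {\em partition attached to $x$}. Each $|X_j|$ is divisible
by $d$. An edge $T$ of $x$ splits no $X_j$ if $d\mid|T|$, and exactly one
otherwise. We give $X$ a cyclic order in which all edges of $x$ are
arcs, and the $X_j$ the induced orders.

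\begin{prop} \label{flag}
Assume (\ref{strict}) and that $E$ is semiample. Then for $h\geq3$ and
small $\eps>0$, the pull-back of $D_h-\eps Z_h$ to $\Mb_{0,h}$ is
semiample.
\end{prop}

{\em Proof.} If $d=1$, this pull-back is
$\eps(\sum\psi_j-\sum\delta_T)$, which is ample. Let $d\geq2$. The
pull-back is then $E_h-\eps Z$, where $E_h$ is the pull-back of $D_h$ and
$Z=\sum_{d\mid|T|}\delta_T$. The sections of $mE_h$ are the forms with
$\mu=mb_1$ and $\ord_T\geq mb_{|T|}$ for all $T$.

Attaching a fixed curve with $g-h+1$ markings at one point embeds
$\Mb_{0,h}$ in $\Mb_{0,g}$, and $E$ restricts to $E_h$. So $E_h$ is
semiample, and the stable base locus of $E_h-\eps Z$ shrinks as $\eps$
decreases. It is therefore enough to show that each point $x$ lies
outside it for some $\eps>0$. We argue by induction on $h$.

Suppose first that $x$ lies on $Z$. The partition attached to $x$ then
has at least two parts, and the image of $x$ in $\Mb_{0,X_j}$ does not
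lie on $Z$. By induction, there are sections $s_j$ of $mE_{|X_j|}$ which
vanish on $Z$ and not at this image. (If $|X_j|\leq3$, take the invariant
form, which is unique up to a scalar.) Set $s=\prod_js_j$. Then
$$
\ord_Ts\geq m\sum_jb_{|T\cap X_j|}\geq mb_{|T|},
$$
so $s$ is a section of $mE_h$. Its divisor is the sum of the pull-backs of
those of the $s_j$ and of the
$m(\sum_jb_{|T\cap X_j|}-b_{|T|})\delta_T$. None of these contains $x$.

By (\ref{strict}) and the vanishing of the $s_j$ on $Z$, the equality
$\ord_Ts=mb_{|T|}$ can hold in two cases only:

i) $T$ splits no $X_j$, so that $d\mid|T|$;

ii) $T$ splits exactly one $X_j$, and $d\nmid|T|$.

\noindent
The function $f=\omega_X/\prod_j\omega_{X_j}$ is invertible on
$\cM_{0,h}$. Counting arcs, we find that $\ord_Tf\geq1$ in case i) and
$\ord_Tf\geq0$ in case ii), with equality when $T$ is an edge of $x$. For
large $n$, $s^nf$ is thus a section of $nmE_h-Z$ which does not vanish at
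$x$.

Suppose now that $x$ does not lie on $Z$. Let $\varphi$ be the morphism
with connected fibers defined by $E_h$. If the fiber through $x$ met $Z$,
it would contain an irreducible curve meeting $Z$ and not contained in
it. This curve would have negative degree for every $E_h-\eps Z$, so it
would lie in all their stable base loci, contrary to the first case.
Hence $\varphi(x)\notin\varphi(Z)$, and a multiple of $E_h$ has a section
vanishing on $Z$ and not at $x$. \hfill\qed

\section{Divisors with nonzero coefficients} \label{nonzero}

In this section, we prove:

\begin{prop} \label{positive}
Let $g\geq3$ and let $D$ be a nef divisor satisfying (\ref{strict}), with
$b_i>0$ for $0<i<g$. If $E$ is semiample, so is $D$.
\end{prop}

\subsection{Special and ordinary vertices}

Let $v$ be a vertex of genus $h$ and valence $n$ in a stable graph
$\Gamma$ of genus $g$. The half-edges at $v$ fall into {\em blocks},
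according to the component of the topological space $\Gamma-\{v\}$ which
they enter. A half-edge is separating if and only if it forms a block by
itself. Call $v$ {\em special} in the following cases:

(I) $h=0$ and all half-edges are separating;

(II) $h=1$ and $n=1$;

(III) $h=1$, $n=2$ and the two half-edges form a block;

(IV) $h=0$, $n=4$ and there are two blocks of size two.

\noindent
Call $v$ {\em ordinary} otherwise. The restriction of $D$ to $\Mb_\Gamma$
is a sum of nef divisors $D_v$ on the factors.

\begin{lemma} \label{vertices}
If $v$ is special, $D_v$ is semiample. If $v$ is ordinary,
$\mathbf B_+(D_v)$ is contained in the boundary of $\Mb_{h,n}$.
\end{lemma}

{\em Proof.} In case (I), $D_v$ is a restriction of $E$. In the other
special cases, any nef divisor is semiample: this is clear for
$\Mb_{1,1}$ and $\Mb_{0,4}$, and the nef cone of $\Mb_{1,2}$ is spanned by
the semiample classes $\la$ and $\psi_1$.

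Let $v$ be ordinary. Let $c_j$ be the coefficient of the $j$th half-edge,
and $c_T$ that of the node which appears when the points of $T$ move to
a rational bubble. Set $e_T=\sum_{j\in T}c_j-c_T$.

At a trivalent rational vertex with half-edges $x,y,z$, we have
$c_z\leq c_x+c_y$, and the inequality is strict unless $\{x,y\}$ is a
block. Indeed, if all three are separating, this is (\ref{strict}). If
$z$ is nonseparating, so is one of $x,y$, and the other one has a positive
coefficient. If $\{x,y\}$ is a block, this is (\ref{F1}). It follows that
$e_T$ is nonnegative and increases with $T$, and that $e_{\{x,y\}}>0$
unless $\{x,y\}$ is a block.

If $h\geq2$, the degree of $D_v$ on a general fiber of the map forgetting
$j$ is $(2h-2)c_j+\sum_{i\neq j}e_{\{i,j\}}>0$. The result follows from (B)
and (C).

If $h=1$, then $n\geq2$. The relations $\dirr=12\la$ and
$\psi_j=\la+\sum_{T\ni j}\delta_{0,T}$ give
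$$
D_v=\Big(a-12\beta+\sum_jc_j\Big)\la+\sum_Te_T\,\delta_{0,T}.
$$
The pairs $\{x,y\}$ which are not blocks form a connected graph on the
half-edges. The product $\pi$ of the corresponding forgetful maps to
$\Mb_{1,2}$ is therefore quasi-finite on $\cM_{1,n}$. By (\ref{F1}), the
coefficient of $\la$ is at least $e_{\{1,\ldots,n\}}>0$. As $\la$ and
$\delta_{0,\{x,y\}}$ span the divisor classes of $\Mb_{1,2}$, we see that
$D_v$ is the sum of the pull-back by $\pi$ of a small ample divisor and
of an effective boundary divisor. So $D_v$ is big on each subvariety
meeting $\cM_{1,n}$, and (C) applies.

If $h=0$, we may assume that $n\geq4$ and that $1$ and $2$ lie in the same
block. Recall that $\psi_i+\psi_j$ is the sum of the $\delta_T$ separating
$i$ from $j$. Use this relation with weight $c_j/2$ for the pairs $(1,j)$
and $(2,j)$, $j\geq3$, and with weight $\beta-\sum_{j\geq3}c_j/2$ for
$(1,2)$. A node separating $1$ from $2$ has coefficient $\beta$, so we get
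$$
D_v=\sum_{T\subset\{3,\ldots,n\}}e_T\,\delta_T .
$$
As we are not in case (IV), the pairs $\{x,y\}$ which are not blocks form
a connected graph on $\{3,\ldots,n\}$. We conclude as before, using the
forgetful maps to $\Mb_{0,\{1,2,x,y\}}$. \hfill\qed\medskip

Boundary expressions of this kind were used in \cite{GKM} to prove
nefness.

\subsection{A stratification of $\Mb_g$}

Call a connected subgraph of $\Gamma$ {\em special} if contracting its
edges yields a special vertex. Call $\Gamma$ {\em reduced} if no special
subgraph contains an edge.

\begin{lemma} \label{union}
The union of two special subgraphs with a common vertex is special.
\end{lemma}

The proof is given in sect.\ \ref{app:union}. It follows that the maximal
special subgraphs of the dual graph of a stable curve are disjoint, and
that contracting them gives a reduced graph. For $\Gamma$ reduced, let
$U_\Gamma$ be the set of curves which give $\Gamma$ in this way.

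Write $\Mb_\Gamma=P\times Q$, where $P$ and $Q$ are the products over the
ordinary and the special vertices, and let $\pa P$ be the boundary of
$P$. Consider a curve coming from $(P-\pa P)\times Q$. By Lemma
\ref{union}, any special subgraph of its dual graph is contained in the
preimage of a special subgraph of $\Gamma$, that is, of a special vertex.
So the curve lies in $U_\Gamma$, and it determines which of its nodes come
from $\Gamma$. Therefore
$$
U_\Gamma=[((P-\pa P)\times Q)/\Aut\Gamma].
$$
A curve coming from $\pa P\times Q$ lies in some $U_{\Gamma'}$ with
$\dim P'<\dim P$, because the ordinary vertices of $\Gamma'$ are among the
components into which the ordinary vertices of $\Gamma$ have degenerated.

Order the reduced graphs so that $\dim P$ does not decrease. Fix
$\Gamma$, let $W$ be the union of the strata preceding $U_\Gamma$, and set
$W'=W\cup U_\Gamma$. Then $W$ and $W'$ are closed, and the preimage of $W$
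in $\Mb_\Gamma$ is $\pa P\times Q$. Let $I$ and $I'$ be their ideals.

\subsection{Extension across a stratum}

\begin{lemma} \label{step}
For any $N\geq1$ there is $N'$ such that the following holds.

1) For $m\gg0$, each section of $mD$ modulo $I^{N'}$ agrees on $W$ with a
section of $mD$ modulo $I'^N$.

2) For $x$ in $U_\Gamma$ and $m\gg0$, some section of $mD$ modulo $I'^N$
does not vanish at $x$.
\end{lemma}

{\em Proof.} Set $Y=[Y_N/\Aut\Gamma]$. The map $\rho:Y\to\Mb_g$ is
finite, and outside $W$ it is a closed embedding with ideal $I'^N$. Let
$K$ and $C$ be the kernel and cokernel of $\cO\to\rho_*\cO_Y$. Then $C$
and $(K+I'^N)/I'^N$ are supported on $W$. By the Artin--Rees lemma, there
is $q\geq1$ with $I^q\cap K\subset I'^N$. Choose $q'\geq q$ with
$I^{q'-q}C=0$.

Let $\sigma$ be a section of $mD$ modulo $I^{q'}$, and $\tau$ a section on
$Y$ which agrees with $\sigma$ modulo $I^{q'}\cO_Y$. The sheaf
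$I^{q'}\rho_*\cO_Y$ lies in the image of $I^q$. So there is locally a
section of $mD$ which restricts to $\tau$ and is congruent to $\sigma$
modulo $I^q$, and it is unique modulo $I^q\cap K$. The pair
$(\sigma,\tau)$ thus defines a section modulo $I'^N$.

Let $B$ be the divisor of Prop.\ \ref{split} attached to the ordinary
vertices. It has the same support in $Y$ as $I\cO_Y$. Choose $n$ with
$\cO_Y(-nB)\subset I^{q'}\cO_Y$. By Lemma \ref{vertices}, Lemma \ref{ext},
a) applies to $(P,\pa P)$ and to the factors on $P$ of the finitely many
$G_\nu$, $|\nu|<N$. Let $n'$ be the integer which it attaches to $n$.
Finally, choose $N'\geq q'$ with $I^{N'}\cO_Y\subset\cO_Y(-n'B)$. None of
these choices depends on $m$.

Let us prove 1). A section $\sigma$ modulo $I^{N'}$ gives a section on the
divisor $n'B$ of $Y_N$. By Prop.\ \ref{split} and the K\"unneth formula,
this is a family of sections of the $G_\nu(mD)$, each of which is a sum
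of products of a section on $n'\pa P$ and a section on $Q$. Extend the
first factors by Lemma \ref{ext} and apply Prop.\ \ref{split} again. We
get a section on $Y_N$ which agrees with $\sigma$ on $nB$. Its average
over $\Aut\Gamma$ is the required $\tau$.

Let us prove 2). By Lemmas \ref{vertices} and \ref{ext}, a multiple of $D$
has a section on $P\times Q$ which vanishes on $nB$ and at no preimage of
$x$. Replacing it by the product of its translates, we may assume that it
is invariant under $\Aut\Gamma$. Lift a power of it to $Y_N$ by Prop.\
\ref{split}, average, and take $\sigma=0$. \hfill\qed\medskip

{\em Proof of Prop.\ \ref{positive}.} There are finitely many strata.
Choose the orders of the neighborhoods in Lemma \ref{step} starting from
the last stratum, for which $W'=\Mb_g$. Given $x$ and $m\gg0$, part 2)
gives a section which is nonzero at $x$. Part 1) extends it across each
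of the later strata without changing its value at $x$. \hfill\qed

\section{Semiample divisors} \label{results}

\begin{thm} \label{main}
Let $g\geq3$, and let $D$ be a nef divisor on $\Mb_g$ over $\CC$ which
satisfies (\ref{strict}).

1) $D$ is semiample if and only if its pull-back $E$ to $\Mb_{0,g}$ is
semiample.

2) If $g\leq19$, then $D$ is semiample.
\end{thm}

{\em Proof.} Assume that $E$ is semiample. If $\beta=0$, then $D=a\la$ by
(\ref{F1}). Let $\beta>0$, so that $a\geq10\beta>0$. If $d=g$, apply
Prop.\ \ref{positive}. If $d<g$, we check the hypothesis of Prop.\
\ref{reduce}.

For $h\geq3$, $D_h-\eps Z_h$ is nef by Lemma \ref{ineq}, Prop.\ \ref{flag}
and (A), and it is semiample by Prop.\ \ref{positive}. For $h=1$, we have
$b_1=0$ and $D_1=(a-12\beta)\la$, with $a\geq12\beta$. For $h=2$, let
$-b$ be the coefficient of $\delta_1$ in $D_2-\eps Z_2$. The relation
$10\la=\dirr+2\delta_1$ gives
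$$
D_2-\eps Z_2=(a-12\beta+b)\la+(\beta-b/2)(12\la-\dirr).
$$
Both coefficients are nonnegative, and $12\la-\dirr$ defines the morphism
from $\Mb_2$ to the quotient of the space of binary sextics (see
\cite{Ha}).

This proves 1), the other implication being obvious. Part 2) follows from
1) and (D). \hfill\qed\medskip

\begin{cor} \label{families}
The divisors (\ref{Dgd}) are semiample for every $g\geq3$.
\end{cor}

{\em Proof.} They satisfy (\ref{F1}), (\ref{F2}) and (\ref{strict}). By (A)
and Thm.\ \ref{main}, it suffices to show that $E$ is semiample. For
$12\la-\dirr$, $E=0$. For $D_{g,d}$, let $x$ be a point of $\Mb_{0,g}$, and
use the partition and cyclic orders of sect.\ \ref{genus0}. The form
$s=\prod_j\omega_{X_j}^2$ satisfies $\ord_Ts\geq0$ for all $T$, and
$\ord_Ts\geq2$ if $d\nmid|T|$, because such a $T$ splits some $X_j$. For
the edges of $x$, we have $\ord_Ts=b_{|T|}$. So $s$ is a section of $E$
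which does not vanish at $x$. \hfill\qed\medskip

\begin{thm} \label{low}
For $g=4,5,6$, every nef divisor on $\Mb_g$ over $\CC$ is semiample.
\end{thm}

{\em Proof.} By Thm.\ \ref{main}, we need only consider the nef divisors
for which (\ref{strict}) fails. Set
$$
R=(\beta-b_1/2)(12\la-\dirr)+(a-12\beta+b_1)\la .
$$
It is semiample by (\ref{F1}) and Cor.\ \ref{families}.

For $g=4$, (\ref{F3}) reads $4b_1\geq3b_2$, and (\ref{strict}) always
holds.

For $g=5$, (\ref{F3}) reads $3b_1\geq2b_2$, and (\ref{strict}) can fail
only for $i=j=2$. Then $b_1=2b_2$ and
$$
D=b_2(10\la-\dirr-2\delta_1-\delta_2)+R .
$$
The divisor in parentheses is $10\la-\delta-\delta_1$, which is semiample
(\cite{HH}, sect.\ 2.2).

For $g=6$, (\ref{F3}) reads $3b_1+b_3\geq3b_2$ and $2b_1+b_2\geq2b_3$.
These give $b_2\leq b_1+b_3/3$, $b_3\leq b_1+b_2/2$ and $5b_2\leq8b_1$. So
(\ref{strict}) can fail only for $\{i,j\}=\{2,3\}$. Then $b_1=b_2+b_3$ and
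$$
D=\frac{b_2}{2}D_{6,3}+\frac{b_3}{2}D_{6,2}+R,
$$
which is semiample by Cor.\ \ref{families}. \hfill\qed\medskip

\begin{remark}
Semiampleness is invariant under field extension, so these results hold
over any field of characteristic zero.
\end{remark}

\begin{remark}
If $d$ divides $i$, the restriction of $D_{g,d}$ to
$\Mb_{i,1}\times\Mb_{g-i,1}$ comes from $\Mb_i\times\Mb_{g-i}$. The
morphism defined by $D_{g,d}$ therefore contracts $\Delta_i$. For $g=4$
and $d=2$ this restriction is zero, and $\Delta_2$ is mapped to a point.

With $\kappa=12\la-\delta$, we also find that
$$
\kappa+\sum_{d\mid i}\delta_i=\tfrac12D_{g,d}+\tfrac12(12\la-\dirr)+\la
$$
is semiample. Divisors of this shape were studied by D. Choi, who proved
their semiampleness in positive characteristic (\cite{Ch}).
\end{remark}

\begin{remark}
{\it Relation with Keel's counterexample.} The product (\ref{star})
requires both factors to be annihilated by $L_{-1}$ at the node. This can
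fail in the presence of marked points. A nonzero section of
$\psi_1^{\mu_1}\otimes\psi_2^{\mu_2}$ on $\Mb_{0,3}$ is annihilated by
$L_{-1}$ at the third point only if $\mu_1=\mu_2$. So our construction
does not apply to $\psi_1$ along the divisor of $\Mb_{g,2}$ where the two
points collide, which is where Keel's obstruction lies.
\end{remark}

\begin{remark} \label{left}
When (\ref{strict}) fails, $D$ may have degree zero on curves obtained by
translating some of the nodes of an elliptic component. Such components
would have to be counted as special, and Lemma \ref{union} would no
longer hold. Condition (\ref{strict}) is also used in Lemma \ref{ineq} and
Prop.\ \ref{flag}. It would be interesting to know whether Thm.\
\ref{main}, 1) is true without it.
\end{remark}

\appendix
\section{Proofs of Lemmas \ref{ext} and \ref{union}}

\subsection{Proof of Lemma \ref{ext}} \label{app:ext}

Push-forward to the coarse moduli space is exact, and a multiple of any
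divisor comes from that space. We may therefore use Fujita's theorem
(\cite{La}, Thm.\ 1.4.35): given a coherent sheaf and an ample divisor
$A$, the twists of the sheaf by $nA+A'$ have no higher cohomology for $n$
large, uniformly in the nef divisor $A'$.

Assume a). Replacing $L$ by a multiple, we find an ample $A$ and an ideal
$\mathfrak b\subset\cO(-B)$ with zero set $B$, such that
$\mathfrak b(L-A)$ is globally generated. Indeed, take the base ideal of
$L-A-A''$, multiplied by $\cO(-rB)$, where $r\geq1$ and $A''$ is an ample
divisor with $A''-rB$ base point free. This already gives the last
assertion of the Lemma.

Let $\pi$ be the blow-up of $\mathfrak b$, and $\cO(-\Xi)$ the inverse
image of $\mathfrak b$. Then $\pi^*L-\Xi$ is ample. By Fujita's theorem,
$H^1(\pi^*G(m\pi^*L-n\Xi))=0$ for $n$ large and all $m\geq n$. For $n$
large we also have $R\pi_*\cO(-n\Xi)=\mathfrak b^n$ (\cite{La}, Lemma
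5.4.24). Fix such an $n\geq N$. Then each section of $G(mL)$ modulo
$\mathfrak b^n$ lifts to $X$, and it suffices to choose $N'$ with
$\cO(-N'B)\subset\mathfrak b^n$.

Assume b). For small $\eps>0$, the $L-\eps B$ have degree zero on the same
curves. They therefore define the same morphism $\varphi:X\to Y$, with
$\varphi_*\cO_X=\cO_Y$. Replacing $L$ and $B$ by multiples, we may assume
that they come from Cartier divisors on $Y$, with $L$ nef, $B$ effective
and $L-B$ ample. Set $\mathcal R=R^1\varphi_*\cO_X$. By Fujita's theorem,
there is $n_0$ such that
$$
H^1(X,\cO(mL-nB))\to H^0(Y,\mathcal R(mL-nB))
$$
is injective for $m\geq n\geq n_0$. The sections of $\mathcal R$ supported
on $B$ are annihilated by some power $n_1$ of the equation of $B$.

We may assume that $N\geq n_0$; set $N'=N+n_1$. The obstruction to lifting
a section from $N'B$ lies in $H^1(X,\cO(mL-N'B))$ and maps to zero in
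$H^1(X,\cO(mL))$. The section of $\mathcal R(mL-N'B)$ which it defines is
thus supported on $B$, and maps to zero in $\mathcal R(mL-NB)$. So the
obstruction to lifting the restriction to $NB$ vanishes. The last
assertion is clear in this case. \hfill\qed

\subsection{Proof of Lemma \ref{union}} \label{app:union}

Degenerate each vertex of $\Gamma$ to a trivalent graph with rational
vertices. A subgraph is special if and only if its preimage is, so we may
assume that $\Gamma$ is itself of this form. A vertex then has $3$, $1$ or
$0$ separating half-edges; call this number its type. A special subgraph
of kind (II) has one vertex, and one of kind (III) or (IV) has two. The
special subgraphs are therefore the following.

a) Connected subgraphs with vertices of type $3$.

b) A vertex with its loop; a separating edge between two vertices of type
$1$; such an edge together with a loop at one end.

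c) An edge $uv$ between two vertices of type $0$, whose complement in
$\Gamma$ has two components, each adjacent to $u$ and to $v$ (call such an
edge a chord); a double edge between two vertices of type $0$. Both edges
of such a double edge are chords.

Two special subgraphs with a common vertex belong to the same class, as
the types show. In class a), the statement is clear. In class b), the
common vertex has a unique separating edge, and both subgraphs lie in the
union of this edge and of the loops at its ends. As $g\geq3$, there is at
most one such loop, and the statement follows.

In class c), let $e=uv$ and $e'=uv'$ be distinct chords, and $e''$ the
third edge at $u$. Suppose that $v'\neq v$. Since $e$ is a chord, $e'$ and
$v'$ lie in one component of its complement, and $e''$ in the other one.
The latter is adjacent to $v$, so it joins $e''$ to $e$ without meeting
$e'$. This is impossible, because $e'$ is a chord. Hence all chords at $u$
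are parallel. As $g\geq3$, there are at most two of them, and their union
is special. \hfill\qed

\end{document}
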